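\documentclass[11pt,leqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{conj}[theo]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Sb}{\overline S}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\ZZ}{\mathcal Z}
\newcommand{\bg}{{\boldsymbol\gamma}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

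\title[Greatest common divisors on Shimura varieties]{Greatest common divisors on Shimura varieties:\\ Hecke orbits and special points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a closed subscheme of codimension at least two in a Shimura variety $S$. The generalized greatest common divisor of an algebraic point $y$ with respect to $Z$ measures the total length of the locus where $y$ meets $Z$ modulo primes. We show that, outside a proper closed subset of $S$, it is at most $\eps$ times the height of $y$, plus a constant, in two situations. In the first, $S$ is of abelian type and $y$ runs through the orbit of a fixed point under the Hecke operators at finitely many primes. In the second, $S$ is arbitrary and $y$ runs through the special points which are split at a fixed prime. These are counterparts of the theorems of Bugeaud--Corvaja--Zannier, Corvaja--Zannier and Levin for tori. The proof applies one auxiliary construction to many Galois conjugates of $y$ at once.
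\end{abstract}

\maketitle

\section{Introduction}

Bugeaud, Corvaja and Zannier \cite{BCZ} proved that $\log\gcd(a^n-1,b^n-1)=o(n)$ for multiplicatively independent integers $a,b\ge 2$. Silverman \cite{Si2} interpreted the left hand side as a height $h_Z$ with respect to a subscheme $Z$ of codimension two, and related such bounds to Vojta's conjecture for blow-ups. For tori the general statement is due to Corvaja and Zannier \cite{CZ} in dimension two and to Levin \cite{Le} in all dimensions: if $Z\subset\mathbb G_m^n$ has codimension at least two, then the greatest common divisor attached to $Z$ is at most $\eps$ times the height on any finitely generated subgroup, outside a proper closed subset.

In this paper we take up the same problem for Shimura varieties. The role of a finitely generated group is played by the orbit of a point under the Hecke operators at a finite set of primes. We also consider special points. Their heights, unlike those of torsion points, are in general unbounded, so that the problem has content for them as well. The intersection of such points with a divisor is typically comparable to the height, a fact which underlies the theorems on exceptional reductions in \cite{Ch} and \cite{SSTT}. In higher codimension, a count of sections gives $h_Z\le c\,h+O(1)$ on an open set, with a constant $c>0$ depending on $Z$, cf.~\cite{GP}. To our knowledge it was not known that $c$ can be taken arbitrarily small. The proofs for tori rest on the subspace theorem over a fixed number field, whereas here the degrees of the points tend to infinity.

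To state the results, let $(G,X)$ be a Shimura datum and let $K\subset G(\Af)$ be a neat compact open subgroup. Let $\Sh_K$ be the associated Shimura variety and let $\Sh$ be the projective limit over all levels, with its right action of $G(\Af)$. We fix a connected component $S$ of $\Sh_K$ over $\Qb\subset\C$. Let $\Sb=S\sqcup\partial S$ be its Baily--Borel compactification, and let $h\ge1$ be a height attached to an ample line bundle on $\Sb$.

A closed subscheme $Z\subset\Sb$ has local heights $\lambda_Z(y,v)\ge0$, which measure the $v$-adic proximity of a point $y\notin Z$ to $Z$. Here $v$ runs through the space $M$ of all places of $\Qb$, with its usual measure (see section~\ref{sec:heights}). A {\it cutoff} is a family $b=(b_p)_{p\le\infty}$ of non-negative real numbers, almost all zero. We write $b_v=b_p$ for $v\mid p$, and define
\begin{equation}\label{eq:gcd}
h^b_Z(y)=\int_{\{v\in M\,\mid\,\lambda_{\partial S}(y,v)\le b_v\}}\lambda_Z(y,v)\,dv .
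\end{equation}
Thus the places at which $y$ is close to the boundary are discarded. If $S$ is compact, nothing is discarded, and $h^b_Z$ is Silverman's height $h_Z$, archimedean places included. In general, $h^b_Z$ dominates intersection numbers on integral models. Namely, let $\ZZ$ be a closed subscheme of a separated scheme $\mathcal S$ of finite type over a ring of integers. For a point $y$ of $\mathcal S\smallsetminus\ZZ$ with values in a number field $E$, put
$$
(y\cdot\ZZ)=\frac1{[E:\Q]}\sum_{\mathfrak p}\operatorname{length}\big(\OO_{E,\mathfrak p}/y^*\mathcal I_{\ZZ}\big)\,\log N\mathfrak p ,
$$
where $\mathfrak p$ runs through the primes at which $y$ is integral. If $\mathcal S$ is a model of $S$ and $Z$ is the closure of the generic fiber of $\ZZ$, then $(y\cdot\ZZ)\le h^b_Z(y)+O(1)$ for a suitable $b$.

Let $\Sigma$ be a finite set of primes and let $\Q_\Sigma=\prod_{\ell\in\Sigma}\Q_\ell$. A {\it $\Sigma$-Hecke orbit} is the image in $\Sh_K$ of $\tilde x\,G(\Q_\Sigma)$, for some $\tilde x\in\Sh(\Qb)$. We call a special point {\it split at $\ell$} if the image in $G^{\ad}$ of its Mumford--Tate torus splits over $\Q_\ell$.

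\begin{theo}\label{main}
Let $\HH\subset S(\Qb)$ be one of the following sets.

\noindent (i) {\rm (Hecke orbits)} The intersection of $S$ with a $\Sigma$-Hecke orbit, where $(G,X)$ is of abelian type.

\noindent (ii) {\rm (special points)} The set of special points which are split at some $\ell\in\Sigma$, where $(G,X)$ is arbitrary.

\noindent Let $Z\subset\Sb$ be a closed subscheme such that $Z\cap S$ has codimension at least two in $S$. Then, for every $\eps>0$ and every cutoff $b$, there are a constant $C$ and a closed subset $Y\subsetneq S$ containing $Z\cap S$ such that
$$
h^b_Z(y)\le\eps\,h(y)+C\qquad\text{for all }y\in\HH\smallsetminus Y .
$$
\end{theo}

No hypothesis is made on the base point of the orbit, and $Z$ may or may not be special. By the Andr\'e--Pink--Zannier theorem \cite{RY2} in case (i), and the Andr\'e--Oort theorem \cite{PST} in case (ii), one can afterwards take $Y$ to be the union of $Z\cap S$ and finitely many proper weakly special subvarieties. These two theorems are not used in the proof.

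We spell out two cases. Let $\mathcal A_g$ be the coarse moduli scheme over $\Z$ of principally polarized abelian varieties of dimension $g$, and let $h_F$ be the stable Faltings height. We call $(B,\lambda_B)$ {\it $\Sigma$-isogenous} to $(A,\lambda_A)$ if there is an isogeny $\varphi:A\to B$ with $\varphi^*\lambda_B=n\lambda_A$, where all prime factors of $n$ lie in $\Sigma$. Let $k$ be a number field.

\begin{cor}\label{cor:Ag}
Let $A$ be a principally polarized abelian variety of dimension $g\ge2$ over $\Qb$. Let $\ZZ\subset\mathcal A_g\otimes\OO_k$ be a closed subscheme whose generic fiber has codimension at least two, and let $\eps>0$. Then
$$
(B\cdot\ZZ)\le\eps\,h_F(B)+O(1)
$$
for all $B$ which are $\Sigma$-isogenous to $A$, outside a proper closed subset of $\mathcal A_g\otimes\Qb$.
\end{cor}

For $g\ge3$ one can take for $\ZZ$ the locus of decomposable principally polarized abelian varieties. For $g=3$ the corollary then bounds the contribution of the primes at which a curve has singular stable reduction while its Jacobian $B$ has good reduction.

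\begin{cor}\label{cor:j}
Let $f_1,f_2\in\OO_k[X_1,\dots,X_n]$ be coprime over $k$, and let $\eps>0$. Let $\mathbf j=(j_1,\dots,j_n)$ run either through the $j$-invariants of $n$-tuples of elliptic curves which are termwise $\Sigma$-isogenous to a fixed $n$-tuple over $\Qb$, or through the $n$-tuples of singular moduli in all of whose CM fields a fixed prime $\ell$ splits. Then, outside a proper closed subset of $\mathbb A^n$, with $E=k(\mathbf j)$,
$$
\frac1{[E:\Q]}\log\#\big(\OO_E/(f_1(\mathbf j),f_2(\mathbf j))\big)\le\eps\,\max_i h(j_i)+O(1).
$$
Here the primes at which some $j_i$ is not integral are to be inverted.
\end{cor}

The proportion of imaginary quadratic fields in which no prime of $\Sigma$ splits tends to zero as $\Sigma$ grows, so the splitting condition excludes few discriminants. Note that Corollary~\ref{cor:j} concerns one Galois orbit of tuples at a time. It does not bound the greatest common divisors of values of Hilbert class polynomials studied by Campagna and Dill \cite{CD}, in which many orbits are added up.

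We expect that the set $\Sigma$ can be dispensed with.

\begin{conj}
The conclusion of Theorem~\ref{main} holds when $\HH$ is the intersection of $S$ with a full Hecke orbit, and when $\HH$ is the set of all special points.
\end{conj}

We do not prove this. For instance, our method says nothing about the quotients of a generic abelian variety by isogenies of large prime multiplier. Also, the constant $C$ and the set $Y$ that we obtain are not effective.

The idea of the proof is the following. Suppose that $m$ Galois conjugates of $y$ are Hecke translates of $y$ of bounded degree. They are then the images of one point $t$ of a fixed finite cover of $S$ under $m$ \'etale maps $p_1,\dots,p_m$, and $m\,h_Z(y)$ is the sum of the heights of $t$ with respect to the subschemes $p_i^{-1}Z$. If these subschemes have few components in common, then, because their codimension is at least two, it costs much less to make a section vanish along all of them together than along each of them separately. The remaining overlaps have smaller dimension than $Z$ and are handled by induction. The observation that Galois conjugates of special points and of points in a Hecke orbit are Hecke neighbors goes back to Edixhoven \cite{Ed} and Edixhoven--Yafaev \cite{EY}. For $\Sigma$-Hecke orbits it was developed in ergodic terms by Richard and Yafaev \cite{RY1}. The condition in (ii) is a form of Linnik's splitting condition.

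Section~\ref{sec:heights} recalls the formalism of local heights. In section~\ref{sec:hecke} we bound the degrees of the components shared by several Hecke translates of $Z$, and in section~\ref{sec:aux} we construct sections vanishing along them. Section~\ref{sec:cluster} proves the inequality for any sequence of points with many conjugates at bounded Hecke distance. In section~\ref{sec:galois} we produce such conjugates in the two cases of the theorem, and section~\ref{sec:proof} concludes.

Apart from the theory of canonical models, two substantial results enter. One is the equidistribution of Hecke points, due to Clozel, Oh and Ullmo \cite{COU} and to Eskin and Oh \cite{EO}, cf.~Theorem~\ref{equi}. The other, needed only in case (i), is the isogeny theorem of Masser and W\"ustholz \cite{MW}, cf.~Lemma~\ref{finite}.

\section{Local heights}\label{sec:heights}

For $p\le\infty$, let $M_p$ be the set of extensions of $|\ |_p$ to $\Qb$, with its $\Gal(\Qb/\Q)$-invariant probability measure, and let $M=\coprod_pM_p$. The integral of a function which depends only on the restriction of $v$ to a number field $E$ is the usual sum over the places of $E$ with weights $[E_v:\Q_p]/[E:\Q]$. An {\it $M$-constant} is a function on $M$ which is constant on each $M_p$ and zero on almost all of them.

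Let $V$ be a projective variety over $\Qb$. To a closed subscheme $Z$ with ideal sheaf $\mathcal I$ there is attached a function $\lambda_Z=\lambda_{\mathcal I}\ge0$ on $(V\smallsetminus Z)(\Qb)\times M$, well defined up to functions bounded by an $M$-constant. Up to such functions, the following hold \cite[\S2]{Si1}.

\smallskip
\noindent (a) $\lambda_{\mathcal I\mathcal J}=\lambda_{\mathcal I}+\lambda_{\mathcal J}$ and $\lambda_{\mathcal I+\mathcal J}=\min(\lambda_{\mathcal I},\lambda_{\mathcal J})$. If $\mathcal I\subset\mathcal J$, then $\lambda_{\mathcal J}\le\lambda_{\mathcal I}$. In particular, if the support of $Z$ is contained in that of $Z'$, then $\lambda_Z\le N\lambda_{Z'}$ for some $N$.

\noindent (b) $\lambda_{f^{-1}Z}=\lambda_Z\circ f$ for a morphism $f$.

\noindent (c) If $F\ne0$ is a section of a line bundle $L$, then $\int_M\lambda_{\dv F}(y,v)\,dv=h_L(y)+O(1)$ for $y\notin\dv F$.
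\smallskip

If $V$ and $Z$ are defined over a number field $k$, we choose $\lambda_Z$ invariant under $\Gal(\Qb/k)$. Then \eqref{eq:gcd} takes the same value at points which are conjugate over $k$. A different choice of local heights is compensated by a change of $b$ and an error $O(1)$. Since our statements concern all cutoffs, they do not depend on these choices.

\begin{lem}\label{functor}
Let $f:\Sb'\to\Sb$ be a morphism between Baily--Borel compactifications with $f(S')\subset S$, let $Z\subset\Sb$ be a closed subscheme, and let $b$ be a cutoff. There is a cutoff $b'$ such that the following hold for all $y\in S'(\Qb)$ with $f(y)\notin Z$.

\noindent (i) If $Z'$ is a closed subscheme of $f^{-1}Z$, then $h^b_{Z'}(y)\le h^{b'}_Z(f(y))+O(1)$.

\noindent (ii) If $f^{-1}(S)=S'$, then $h^b_Z(f(y))\le h^{b'}_{f^{-1}Z}(y)+O(1)$.
\end{lem}

\begin{proof}
By (a) and (b), we have $\lambda_{\partial S}\circ f\le N\lambda_{\partial S'}$ up to an $M$-constant, and in case (ii) also $\lambda_{\partial S'}\le N\lambda_{\partial S}\circ f$. This compares the domains of integration. The integrands are compared by (a) and (b).
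\end{proof}

\begin{lem}\label{model}
Let $\mathcal S$ be a separated model of $S$ of finite type over $\OO_k$. Let $\ZZ\subset\mathcal S$ be a closed subscheme and let $Z\subset\Sb$ be the scheme-theoretic closure of $\ZZ\otimes\Qb$. Then there is a cutoff $b$ with $(y\cdot\ZZ)\le h^b_Z(y)+O(1)$.
\end{lem}

\begin{proof}
Cover $\mathcal S$ by finitely many affine open sets $\mathcal U$. The pairs $(y,v)$, with $v$ finite, for which $y$ is a $v$-integral point of $\mathcal U$ form an $M$-bounded subset of the generic fiber of $\mathcal U$, in the sense of \cite[\S2.6]{BG}. On such a set $\lambda_{\partial S}$ is bounded by an $M$-constant. So is the difference between $\lambda_Z(y,v)$ and $\min_i(-\log|f_i(y)|_v)$, where the $f_i$ generate the ideal of $\ZZ$ on $\mathcal U$. The integral of this minimum is $(y\cdot\ZZ)$.
\end{proof}

\section{Hecke translates of a subvariety}\label{sec:hecke}

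In sections \ref{sec:hecke}--\ref{sec:galois} we assume that $G=G_1\times\dots\times G_r$ is adjoint, with $\Q$-simple factors $G_\alpha$, and that the neat level $K$ is a product of levels of the factors. We also assume that $S$ is the neutral component,
$$
\pi:X^+\longrightarrow S=\Gamma\backslash X^+,\qquad\Gamma=G(\Q)^+\cap K .
$$
Then $\Gamma=\prod\Gamma_\alpha$, $S=\prod S_\alpha$ and $\Sb=\prod\Sb_\alpha$. For a set $I$ of indices we write $S_I=\prod_{\alpha\in I}S_\alpha$. Let $d=\dim S$. We fix a very ample line bundle $L$ on $\Sb$ whose sections are the automorphic forms of some weight \cite{BB}, and we take for $h$ a height attached to $L$.

\subsection{Equidistribution}
For $\gamma\in G(\Q)^+$ and $z=\pi(\xi)\in S(\C)$, let $T_\gamma(z)$ be the family of points $\pi(\gamma'\xi)$, indexed by the cosets $\Gamma\gamma'\subset\Gamma\gamma\Gamma$. The number of these cosets is denoted by $\deg\gamma$.

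\begin{theo}[\cite{COU}, {\cite[Theorem 1.2]{EO}}]\label{equi}
Let $G$ be $\Q$-simple, and suppose that $\deg\gamma_n\to\infty$. Then, for every $z\in S(\C)$, the uniform probability measures on $T_{\gamma_n}(z)$ converge weakly to the invariant probability measure on $S(\C)$.
\end{theo}

There are only finitely many double cosets of bounded degree. Indeed, the groups $\Gamma'=\Gamma\cap\gamma^{-1}\Gamma\gamma$ and $\gamma\Gamma'\gamma^{-1}$ have the same covolume, so both have index $\deg\gamma$ in the finitely generated group $\Gamma$. This leaves finitely many possibilities for them. They determine $\gamma$ up to the normalizer of $\Gamma'$ in $G(\Q)$, which contains $\Gamma'$ with finite index.

We call an irreducible closed subvariety $Z\subset S$ over $\Qb$ {\it primitive} if it is not of the form $S_\alpha\times Z'$ for any $\alpha$. For $r=1$ this means that $Z\ne S$. By a {\it generic point} of a variety over $\Qb$ we mean a complex point which lies on no proper closed subset defined over $\Qb$.

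\begin{lem}\label{spread}
Let $Z$ be primitive, let $z$ be a generic point of $Z$, and let $\eta>0$. There is a finite union $\Psi$ of double cosets such that, for $\gamma\notin\Psi$, the proportion of the points of $T_\gamma(z)$ which lie in $Z$ is at most $\eta$.
\end{lem}

\begin{proof}
Suppose that the proportion exceeds $\eta$ along a sequence of distinct double cosets. After passing to a subsequence, there is a non-empty set $I$ such that the degrees of the components with index in $I$ tend to infinity, while the other components of the double cosets are constant. Write $S=S_I\times S'$ and $z=(z_I,z')$. By Theorem~\ref{equi}, applied to each factor, the measures on $T_\gamma(z)$ converge to the product of the invariant measure on $S_I$ and the uniform measure on a fixed finite family $T_{\gamma'}(z')$. The closed set $Z(\C)$ has mass at least $\eta$ for the limit. Since proper subvarieties of $S_I$ have measure zero, it follows that $S_I\times\{w\}\subset Z$ for some $w\in T_{\gamma'}(z')$.

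Let $Z'$ be the closure of the image of $Z$ in $S'$. Hecke correspondences are finite and defined over $\Qb$, so $w$ has the same transcendence degree over $\Qb$ as $z'$, namely $\dim Z'$. Hence $w$ is a generic point of $Z'$. Therefore $Z=S_I\times Z'$, a contradiction.
\end{proof}

\subsection{Common components}
For $\bg=(\gamma_1,\dots,\gamma_m)$ with $\gamma_i\in G(\Q)^+$, put
$$
\Gamma_\bg=\bigcap_{i=1}^m\gamma_i^{-1}\Gamma\gamma_i,\qquad S_\bg=\Gamma_\bg\backslash X^+ .
$$
The maps $\xi\mapsto\gamma_i\xi$ induce finite \'etale morphisms $p_i:S_\bg\to S$ over $\Qb$. Comparing volumes shows that they all have the same degree $D$. They extend to finite morphisms $p_i:\Sb_\bg\to\Sb$ of normal projective varieties with $p_i^{-1}(S)=S_\bg$. The line bundles $p_i^*L$ are all isomorphic to the sheaf $L_\bg$ of automorphic forms of the chosen weight on $\Sb_\bg$. Degrees of subvarieties will be taken with respect to $L$ or $L_\bg$. For $z\in S(\C)$, the image of the fiber $p_i^{-1}(z)$ under $p_j$ is the family $T_{\gamma_j\gamma_i^{-1}}(z)$, each member being repeated equally often.

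Let $Z\subset\Sb$ be the closure of a primitive subvariety of dimension $e$. Let $\Xi$ be the set of $e$-dimensional irreducible components of $\bigcup_ip_i^{-1}(Z)$. Each of them meets $S_\bg$. For $W\in\Xi$ and $1\le j\le m$, put
$$
n(W)=\#\{\,i\mid W\subset p_i^{-1}(Z)\,\},\qquad\delta_j=\frac1D\sum_{n(W)\ge j}\deg W .
$$

\begin{prop}\label{degrees}
Let $\eta$ and $\Psi$ be as in Lemma~\ref{spread}. Suppose that $m\ge1/\eta$ and that $\gamma_j\gamma_i^{-1}\notin\Psi$ for all $i\ne j$. Then
$$
\delta_j\le(2\eta)^{1/2}\,(m/j)^{3/2}\deg Z\qquad(1\le j\le m).
$$
\end{prop}

\begin{proof}
Let $z$ be the generic point of Lemma~\ref{spread}, and fix $i$. Each of the $D$ points of $p_i^{-1}(z)$ is a generic point of exactly one $W\in\Xi$, and it lies in $p_j^{-1}(Z)$ if and only if $W$ does. For $W\subset p_i^{-1}(Z)$, the projection formula gives $\deg W=\#(W\cap p_i^{-1}(z))\cdot\deg Z$. Hence the $W$ contained in $p_i^{-1}(Z)$ have total degree $D\deg Z$. For $j\ne i$, those which are also contained in $p_j^{-1}(Z)$ have total degree at most $\eta D\deg Z$. Summing over $i$, and over pairs $(i,j)$, we get
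$$
\sum_Wn(W)\deg W=mD\deg Z,
$$
$$
\sum_Wn(W)^2\deg W\le(m+\eta m^2)\,D\deg Z\le2\eta m^2D\deg Z .
$$
Thus $\delta_j\le(m/j)\deg Z$ and $\delta_j\le2\eta\,(m/j)^2\deg Z$. The assertion is the geometric mean of these two bounds.
\end{proof}

\section{Auxiliary sections}\label{sec:aux}

The next statement is a standard count of linear conditions. What matters is that the constant does not depend on the cover.

\begin{prop}\label{sections}
There is a constant $c_0$, depending only on $\Sb$ and $L$, with the following property. Let $\bg$ be any tuple and let $0\le e\le d-2$. Let $\Xi'$ be a finite set of $e$-dimensional irreducible closed subvarieties of $\Sb_\bg$ which meet $S_\bg$, and put $\delta=D^{-1}\sum_{W\in\Xi'}\deg W$. Let $\tau$ be a rational number with
$$
\tau>c_0\,(\delta^{1/2}+\delta^{1/d}).
$$
Then there are an integer $\mu\ge1$ with $\tau\mu\in\Z$ and a section $0\ne F\in H^0(\Sb_\bg,L_\bg^{\tau\mu})$ whose order in the regular local ring $\OO_{\Sb_\bg,W}$ is at least $\mu$, for every $W\in\Xi'$.
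\end{prop}

\begin{proof}
Let $\mathcal D$ be the sheaf of derivations of $\OO_{\Sb}$ with values in the ideal of the reduced boundary. It is coherent, and it restricts to the tangent bundle on $S$. Choose $\beta\ge1$ such that $\mathcal D\otimes L^\beta$ is generated by its global sections.

Each such section $\theta$ lifts along $p_1$ to a derivation $\OO_{\Sb_\bg}\to L_\bg^\beta$. Over $S$ this is clear, as $p_1$ is \'etale there. At a point of codimension one in the boundary, the extension of strictly henselian discrete valuation rings is obtained by adjoining a root $u^{1/n}$ of a uniformizer, and $\theta(u^{1/n})=u^{1/n}\,\theta(u)/nu$ is integral. By normality the lift is regular everywhere. The lifts generate the twisted tangent bundle on $S_\bg$.

Let $c=d-e\ge2$. For $W\in\Xi'$, let $\mathfrak m$ be the maximal ideal of $\OO_{\Sb_\bg,W}$. Choose lifts $\theta_1,\dots,\theta_c$ which, after trivializing $L_\bg$, induce a basis of the dual of $\mathfrak m/\mathfrak m^2$. Suppose that $F\in H^0(L_\bg^a)$ has order at least $j$ along $W$. In a local trivialization, $\theta_{i_1}\cdots\theta_{i_j}F$ is a regular function. Its restriction to $W$ is obtained by contracting the class of $F$ in $\mathfrak m^j/\mathfrak m^{j+1}=\operatorname{Sym}^j(\mathfrak m/\mathfrak m^2)$ with $\theta_{i_1},\dots,\theta_{i_j}$. Therefore these restrictions are symmetric in the indices and glue to a section of $L_\bg^{a+\beta j}$ on $W$. The $\binom{j+c-1}{c-1}$ sections so obtained vanish if and only if $F$ has order at least $j+1$.

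We apply this for $a=\tau\mu$ and $j=0,\dots,\mu-1$. Since $L_\bg$ is globally generated, $h^0(W,L_\bg^n)$ is non-decreasing in $n$. Hence the sections of order at least $\mu$ along every $W\in\Xi'$ form a subspace of codimension at most
$$
\binom{\mu+c-1}{c}\sum_{W\in\Xi'}h^0\big(W,L_\bg^{(\tau+\beta)\mu}\big)=\frac{D\,\delta\,(\tau+\beta)^e}{c!\,e!}\,\mu^d+o(\mu^d).
$$
On the other hand, $h^0(\Sb_\bg,L_\bg^{\tau\mu})\ge D\,\tau^d\mu^d/d!+o(\mu^d)$. So $F$ exists for large $\mu$ as soon as $\tau^d>2^d\,\delta\,(\tau+\beta)^e$. Now $(\tau+\beta)^e\le(2\beta)^d\max(1,\tau)^{d-2}$, so it suffices that $\min(\tau^2,\tau^d)>(4\beta)^d\delta$. We may take $c_0=(4\beta)^d$.
\end{proof}

\section{Clustered sequences}\label{sec:cluster}

Fix a number field $k_0$ which contains the reflex field of $(G,X)$ and over which the components $S_\alpha$ of the canonical models are defined. A sequence in $S(\Qb)$ is {\it generic} if every proper closed subset of $S$ contains only finitely many of its terms.

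\begin{defn}\label{def:cluster}
A sequence $(y_n)$ in $S(\Qb)$ is {\it clustered} if, for every number field $k\supset k_0$ and every $m\ge1$, there is a finite union $\Phi\subset G(\Q)^+$ of double cosets with the following property. For all large $n$, there are a point $\xi_n\in\pi^{-1}(y_n)$ and $m$ distinct cosets $\Gamma\gamma\subset\Phi$ for which $\pi(\gamma\xi_n)$ is conjugate to $y_n$ over $k$.
\end{defn}

Both properties pass to subsequences.

\begin{theo}\label{key}
Let $(y_n)$ be a generic sequence in $S(\Qb)$ whose image in $S_I$ is clustered for every non-empty $I$. Let $Z\subset\Sb$ be a closed subscheme such that $Z\cap S$ has codimension at least two. Then, for every $\eps>0$ and every cutoff $b$,
$$
h^b_Z(y_n)\le\eps\,h(y_n)+O(1)\qquad(n\to\infty).
$$
\end{theo}

\begin{proof}
We use induction on $r$ and, for fixed $r$, on $e=\dim(Z\cap S)$. If $Z\cap S$ is empty, then $\lambda_Z\le N\lambda_{\partial S}$ up to an $M$-constant, so $h^b_Z$ is bounded. In general, the ideal of $Z$ contains a product of powers of the ideals of its reduced irreducible components. By (a), we may therefore assume that $Z$ is integral and meets $S$.

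Suppose that $Z\cap S$ is not primitive. Then $Z=\Sb_\alpha\times Z'$, where $Z'$ has codimension at least two in the product of the remaining factors. The image of $(y_n)$ in that product satisfies the hypotheses of the theorem, and its height is $O(h(y_n))$. We conclude by Lemma~\ref{functor}(i) and the induction on $r$.

From now on $Z\cap S$ is primitive. Suppose that the assertion fails. Passing to a subsequence, we may assume that
\begin{equation}\label{eq:contra}
h^b_Z(y_n)-\eps\,h(y_n)\longrightarrow\infty .
\end{equation}
Let $k\supset k_0$ be a number field over which $Z$ and $L$ are defined. We take $h$ invariant under $\Gal(\Qb/k)$.

\smallskip
\noindent{\it Step 1: choice of the cover.} Put $c_1=3c_0\deg Z$. Choose $0<\eta\le1$ with
\begin{equation}\label{eq:eta}
4c_1\,\eta^{1/(2d)}\le\eps/2 ,
\end{equation}
and choose an integer $m\ge1/\eta$. Let $\Psi$ be as in Lemma~\ref{spread}, enlarged so that $\Psi=\Psi^{-1}\supset\Gamma$, and let $\psi=\#(\Gamma\backslash\Psi)$. For a given coset $\Gamma\gamma$ there are exactly $\psi$ cosets $\Gamma\gamma'$ with $\gamma'\gamma^{-1}\in\Psi$. Hence any set of $m\psi$ cosets contains $m$ cosets $\Gamma\gamma_1,\dots,\Gamma\gamma_m$ with $\gamma_j\gamma_i^{-1}\notin\Psi$ for $i\ne j$.

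We apply this to the $m\psi$ cosets supplied by Definition~\ref{def:cluster}. Since $\Gamma\backslash\Phi$ is finite, we may pass to a subsequence for which $\bg=(\gamma_1,\dots,\gamma_m)$ does not depend on $n$. Let $t_n$ be the image of $\xi_n$ in $S_\bg$. Then $p_1(t_n),\dots,p_m(t_n)$ are all conjugate to $y_n$ over $k$. In particular $t_n$ is algebraic. The sequence $(t_n)$ is generic, because the union of the $k$-conjugates of the image under $p_1$ of a proper closed subset of $S_\bg$ is a proper closed subset of $S$.

\smallskip
\noindent{\it Step 2: choice of the sections.} Let $\Xi$, $n(W)$ and $\delta_j$ be as in Proposition~\ref{degrees}. Since $d\ge2$ and $\eta\le1$, that proposition shows that $\delta_j^{1/2}$ and $\delta_j^{1/d}$ are both at most $\sqrt2\,\deg Z\cdot\eta^{1/(2d)}(m/j)^{3/4}$. So we can choose rational numbers $\tau_j$ with
$$
c_0\,(\delta_j^{1/2}+\delta_j^{1/d})<\tau_j\le c_1\,\eta^{1/(2d)}\,(m/j)^{3/4}.
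$$
As $\sum_{j=1}^m(m/j)^{3/4}\le4m$, condition \eqref{eq:eta} gives
\begin{equation}\label{eq:tau}
\sum_{j=1}^m\tau_j\le\frac\eps2\,m .
\end{equation}
By Proposition~\ref{sections}, there are non-zero sections $F_j$ of $L_\bg^{\tau_j\mu_j}$ which have order at least $\mu_j$ along every $W\in\Xi$ with $n(W)\ge j$.

\smallskip
\noindent{\it Step 3: a local inequality.} Let $\mathcal I_i$ be the ideal sheaf of the subscheme $p_i^{-1}(Z)$ of $\Sb_\bg$, and put
$$
\mathcal J_j=\bigcap_{\substack{P\subset\{1,\dots,m\}\\ \#P=j}}\ \sum_{i\in P}\mathcal I_i .
$$
For $t\notin\bigcup_ip_i^{-1}(Z)$, arrange the numbers $\lambda_Z(p_i(t),v)$ in decreasing order as $\lambda_{(1)}(t,v)\ge\dots\ge\lambda_{(m)}(t,v)$. By (a) and (b), up to an $M$-constant,
$$
\lambda_{(j)}=\max_{\#P=j}\ \min_{i\in P}\ \lambda_{\mathcal I_i}\le\lambda_{\mathcal J_j}.
$$

Let $W\in\Xi$. Since $Z$ is reduced and $p_i$ is \'etale over $S$, the stalk of $\mathcal I_i$ in $\OO_{\Sb_\bg,W}$ is the maximal ideal if $W\subset p_i^{-1}(Z)$, and the unit ideal otherwise. Hence the stalk of $\mathcal J_j$ is the maximal ideal if $n(W)\ge j$, and the unit ideal otherwise.

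Let $\mathfrak a_j$ be the ideal sheaf of $\dv F_j$. The coherent sheaf $(\mathfrak a_j+\mathcal J_j^{\mu_j})/\mathcal J_j^{\mu_j}$ is supported in $\bigcup_ip_i^{-1}(Z)$, and by the choice of $F_j$ its stalk along each $W\in\Xi$ is zero. Thus the union $R$ of the supports of these $m$ sheaves has dimension less than $e$; it is empty if $e=0$. We give $R$ the reduced structure. For some $N$ we have $\mathcal I_R^N\,\mathfrak a_j\subset\mathcal J_j^{\mu_j}$ for all $j$. Therefore, up to an $M$-constant,
$$
\lambda_{(j)}\le\frac1{\mu_j}\,\lambda_{\dv F_j}+N\lambda_R .
$$
Let $Z'\subset\Sb$ be the reduced union of the $k$-conjugates of $p_1(R)$. It is defined over $k$, it is empty or of dimension less than $e$, and $\lambda_R\le\lambda_{Z'}\circ p_1$. Summing over $j$, we obtain, up to an $M$-constant,
\begin{equation}\label{eq:local}
\sum_{i=1}^m\lambda_Z(p_i(t),v)\le\sum_{j=1}^m\frac1{\mu_j}\,\lambda_{\dv F_j}(t,v)+mN\,\lambda_{Z'}(p_1(t),v)
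\end{equation}
for all $t$ outside a proper closed subset of $\Sb_\bg$. In particular this holds for $t=t_n$ when $n$ is large.

\smallskip
\noindent{\it Step 4: summation over the places.} The subschemes $p_i^{-1}(\partial S)$ all have the same support. Hence there is a cutoff $b'$ such that, for every $i$, the inequality $\lambda_{\partial S}(p_i(t),v)\le b_v$ implies $\lambda_{\partial S}(p_1(t),v)\le b'_v$. We integrate \eqref{eq:local} over the set of $v$ for which the latter inequality holds. All terms are non-negative, so (c) gives
$$
\sum_{i=1}^mh^b_Z(p_i(t_n))\le\Big(\sum_{j=1}^m\tau_j\Big)\,h(p_1(t_n))+mN\,h^{b'}_{Z'}(p_1(t_n))+O(1).
$$
The functions $h^b_Z$, $h$ and $h^{b'}_{Z'}$ are invariant under $\Gal(\Qb/k)$, so each $p_i(t_n)$ may be replaced by $y_n$. Dividing by $m$ and using \eqref{eq:tau}, we find
$$
h^b_Z(y_n)\le\frac\eps2\,h(y_n)+N\,h^{b'}_{Z'}(y_n)+O(1).
$$
Here $Z'$, $b'$ and $N$ do not depend on $n$. By the induction on $e$, applied with $\eps/(2N)$, we have $N\,h^{b'}_{Z'}(y_n)\le\frac\eps2\,h(y_n)+O(1)$. This contradicts \eqref{eq:contra}.
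\end{proof}

\begin{rem}
The hypothesis on the codimension enters through the exponent $1/2$ in Proposition~\ref{sections}. It cannot be omitted: if $S$ is compact and $Z$ is an ample divisor, then $h^b_Z$ is itself an ample height.
\end{rem}

\section{Galois conjugates at bounded Hecke distance}\label{sec:galois}

We keep the assumptions of section~\ref{sec:hecke}, and impose one more condition on the level of each factor, and hence on $K$. We require that
\begin{equation}\label{eq:level}
K=K^\Sigma\times\prod_{\ell\in\Sigma}K_\ell ,
\end{equation}
where $K_\ell$ stabilizes a lattice $\Lambda_\ell$ in $\Lie G\otimes\Q_\ell$ and acts trivially on $\Lambda_\ell/\ell^2\Lambda_\ell$. In particular $K_\ell$ is a pro-$\ell$ group.

As $G$ is adjoint, $\Sh(\C)=G(\Q)^+\backslash X^+\times G(\Af)$, and the neat group $K$ acts freely on $\Sh$ with quotient $\Sh_K$. The action of $G(\Af)$ commutes with $\Gal(\Qb/k_0)$. For these facts and for the reciprocity law used below, see \cite{De} or \cite{Mi}.

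\subsection{Two lemmas}
We first translate Definition~\ref{def:cluster} into adelic terms.

\begin{lem}\label{adelic}
Suppose that, for every $k\supset k_0$ and every $m$, there is a compact set $\Omega\subset G(\Af)$ with the following property. For all large $n$, there are a lift $\tilde y_n\in\Sh(\Qb)$ of $y_n$ and elements $w_1,\dots,w_m\in\Omega$, in distinct cosets $w_iK$, such that the image of each $\tilde y_nw_i$ in $\Sh_K$ is conjugate to $y_n$ over $k$. Then $(y_n)$ is clustered.
\end{lem}

\begin{proof}
Write $\tilde y_n=[\xi_n,\kappa]$ with $\xi_n\in X^+$ and $\kappa\in K$. The image of $[\xi_n,\kappa w_i]$ lies in $S$, since $S$ is defined over $k$. Hence $\kappa w_i\in\gamma_i^{-1}K$ for some $\gamma_i\in G(\Q)^+$, and the image is $\pi(\gamma_i\xi_n)$. The cosets $\Gamma\gamma_i$ are distinct. They lie in $\Phi=G(\Q)^+\cap K\Omega^{-1}K$, which is a finite union of double cosets.
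\end{proof}

The second lemma says that a large orbit of a compact $\ell$-adic group contains many points close to any one of its members.

\begin{lem}\label{ladic}
For $\ell\in\Sigma$ and $a\ge0$ there is a compact set $\Omega_{\ell,a}\subset G(\Q_\ell)$ with the following property. Let $U\subset G(\Q_\ell)$ be a compact subgroup which stabilizes some lattice $\Lambda$ in $\Lie G\otimes\Q_\ell$ and acts trivially on $\Lambda/\ell^2\Lambda$. If $[U:U\cap K_\ell]\ge\ell^a$, then $U\cap\Omega_{\ell,a}$ meets at least $\ell^a$ cosets of $K_\ell$.
\end{lem}

\begin{proof}
Let $s=\dim G$. The adjoint representation and a basis of $\Lambda_\ell$ identify $G(\Q_\ell)$ with a closed subgroup of $\mathrm{GL}_s(\Q_\ell)$, in such a way that $K_\ell\subset1+\ell^2M_s(\Z_\ell)$. Let $\Omega_{\ell,a}$ be the set of $w\in G(\Q_\ell)$ for which $w$ and $w^{-1}$ lie in $\ell^{-as}M_s(\Z_\ell)$.

Since $U$ is a pro-$\ell$ group, its open subgroup $H=U\cap K_\ell$ has index exactly $\ell^a$ in some subgroup $H'\subset U$. It suffices to show that $H'\subset\ell^{-as}M_s(\Z_\ell)$. Let $w\in H'$. The orbits of $w$ on $H'/H$ have $\ell$-power length, so $w^{\ell^a}\in H\subset K_\ell$. Put $A=\ell^{-2}\log w$. Then
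$$
\ell^aA=\ell^{-2}\log w^{\ell^a}\in M_s(\Z_\ell).
$$
On the other hand, $A$ preserves $\Lambda$, so its characteristic polynomial is integral. Thus $\Z_\ell[A]$ is spanned by $1,A,\dots,A^{s-1}$, and it is a closed subset of $\ell^{-as}M_s(\Z_\ell)$. It contains $w=\sum_{i\ge0}(\ell^{2i}/i!)\,A^i$.
\end{proof}

\subsection{Hecke orbits}
In this subsection $(G,X)$ is the adjoint datum of a datum $(G',X')$ of Hodge type. The next lemma is well known, cf.~\cite{RY1}.

\begin{lem}\label{finite}
A $\Sigma$-Hecke orbit in $\Sh_K$ contains only finitely many points of bounded degree. The same holds in the Shimura variety attached to any product of simple factors of $G$.
\end{lem}

\begin{proof}
The second assertion follows from the first by keeping the remaining coordinates fixed. For the first, let $\varphi:G'\to G$ be the projection. We can write the base point as $\tilde x=\varphi(\tilde x')\,c$, with $\tilde x'\in\Sh(G',X')(\Qb)$ and $c\in G(\Af)$. The group $\varphi(G'(\Q_\Sigma))$ has finite index in $G(\Q_\Sigma)$, by the finiteness of local Galois cohomology. So for $g\in G(\Q_\Sigma)$ we have $cgc^{-1}=\varphi(g')\,u$, with $g'\in G'(\Q_\Sigma)$ and $u$ in a fixed finite set, and then $\tilde xg=\varphi(\tilde x'g')\,uc$. Hence the orbit is covered by the images of the $\Sigma$-Hecke orbit of $\tilde x'$, at a sufficiently small level, under finitely many finite morphisms. It is therefore enough to treat the latter orbit.

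Its points give polarized abelian varieties isogenous to a fixed one. By \cite{MW}, the minimal degree of such an isogeny is bounded in terms of the fixed abelian variety and the degree of a field of definition. So the points of bounded degree have bounded Faltings height. They are finite in number by \cite{Fa}, because the morphism to the Siegel modular variety is finite.
\end{proof}

\begin{prop}\label{hecke}
A generic sequence $(y_n)$ in $S$ which lies in a $\Sigma$-Hecke orbit is clustered, and so are its images in the $S_I$.
\end{prop}

\begin{proof}
The images are again generic sequences in $\Sigma$-Hecke orbits to which Lemma~\ref{finite} applies, so it suffices to give the argument for $S$. Let $y_n$ be the image of $\tilde y_n=\tilde xg_n$, with $g_n=(g_{n,\ell})\in G(\Q_\Sigma)$. Let $k$ and $m$ be given. We may enlarge $k$ so that the image of $\tilde x$ in $\Sh_K$ is $k$-rational. Then $\sigma(\tilde x)=\tilde x\rho(\sigma)$ for a continuous homomorphism $\rho:\Gal(\Qb/k)\to K$, and
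$$
\sigma(\tilde y_n)=\tilde y_n\cdot g_n^{-1}\rho(\sigma)g_n .
$$
By \eqref{eq:level}, the image of this point in $\Sh_K$ depends only on the components of $\rho(\sigma)$ at $\Sigma$. The image of $\rho$ in $\prod_{\ell\in\Sigma}K_\ell$ is a closed subgroup of a product of pro-$\ell$ groups for distinct primes $\ell$. Hence it is a product $\prod U_\ell$. Put $U_{n,\ell}=g_{n,\ell}^{-1}U_\ell\,g_{n,\ell}$. Then the conjugates of $y_n$ over $k$ are exactly the images of the points $\tilde y_nw$ with $w\in\prod_\ell U_{n,\ell}$. In particular,
$$
[k(y_n):k]\le\prod_{\ell\in\Sigma}\,[U_{n,\ell}:U_{n,\ell}\cap K_\ell].
$$
The left hand side tends to infinity by Lemma~\ref{finite}. So, for large $n$, there is an $\ell\in\Sigma$ for which the index is at least $\ell^m$. Lemma~\ref{ladic} applies to $U_{n,\ell}$, with the lattice $g_{n,\ell}^{-1}\Lambda_\ell$. Thus the hypothesis of Lemma~\ref{adelic} holds with $\Omega=\bigcup_{\ell\in\Sigma}\Omega_{\ell,m}$.
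\end{proof}

\subsection{Special points}
Now the adjoint datum $(G,X)$ is arbitrary again.

\begin{prop}\label{special}
Let $\ell\in\Sigma$. A sequence of special points of $S$ which are split at $\ell$ is clustered, and so are its images in the $S_I$.
\end{prop}

\begin{proof}
The images consist of special points which are split at $\ell$, so again it suffices to treat $S$. Let $k$ and $m$ be given, and put $N=[k:\Q]!$. We construct a compact set $\Omega$ as in Lemma~\ref{adelic} which works for every special point $y=\pi(\xi)$ that is split at $\ell$.

Let $T\subset G$ be the Mumford--Tate torus of $\xi$, let $\mu$ be its Hodge cocharacter, and let $E$ be the field of definition of $\mu$. As $T$ splits over $\Q_\ell$, the prime $\ell$ splits completely in $E$. Let $E'=kE$ and $\tilde y=[\xi,1]$. By the reciprocity law, $\Gal(\Qb/E')$ acts on $\tilde y$ through translation by the elements $N_{E'/\Q}\,\mu(s)\in T(\Af)$, where $s$ runs through the finite id\`eles of $E'$, and all these elements occur.

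Choose a place $\mathfrak l\mid\ell$ of $E'$. It induces an embedding $E\to\Q_\ell$, which turns $\mu$ into a cocharacter $\mu_{\mathfrak l}$ of $T$ over $\Q_\ell$. The degree $f=[E'_{\mathfrak l}:\Q_\ell]$ is at most $[k:\Q]$. For $s\in\Q_\ell^\times\subset(E'_{\mathfrak l})^\times$ we have $N_{E'/\Q}\,\mu(s)=\mu_{\mathfrak l}(s)^f$. Put $\nu=\mu_{\mathfrak l}^N$. Since $f$ divides $N$, the image of $\tilde y\,\nu(s)$ in $\Sh_K$ is conjugate to $y$ over $k$ for every $s\in\Q_\ell^\times$. The weights of $\nu$ on $\Lie G$ are $-N$, $0$ and $N$, and all three occur.

The group $U=\nu(1+\ell^2\Z_\ell)$ satisfies the first hypothesis of Lemma~\ref{ladic}, for any lattice adapted to the weight decomposition. If $[U:U\cap K_\ell]\ge\ell^m$, that lemma provides $m$ suitable elements of $\Omega_{\ell,m}$.

Otherwise the index divides $\ell^m$. Then $\nu(s_0)\in K_\ell$ for $s_0=(1+\ell^2)^{\ell^m}$. The three projectors onto the weight spaces of $\nu$ are polynomials in $\nu(s_0)$, whose coefficients depend only on the distinct eigenvalues $s_0^{-N},1,s_0^N$. So these projectors lie in a bounded set of matrices which does not depend on $y$. Therefore the elements $\nu(\ell^i)$, $0\le i<m$, lie in a compact subset $\Omega'\subset G(\Q_\ell)$ which does not depend on $y$. They lie in distinct cosets of $K_\ell$, because for $i\ne0$ the element $\nu(\ell^i)$ has an eigenvalue which is not a unit. We may take $\Omega=\Omega_{\ell,m}\cup\Omega'$.
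\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{main}]
If $\dim S\le1$, then $Z\cap S$ is empty and $h^b_Z$ is bounded. So let $\dim S\ge2$.

Assume first that $G$, $K$ and $S$ are as in section~\ref{sec:galois}. There are countably many proper closed subsets of $S$ over $\Qb$. Choose an increasing sequence $Y_1\subset Y_2\subset\cdots$ of them, with $Y_1\supset Z\cap S$, such that each one is contained in some $Y_n$. If the theorem were false, we could find $y_n\in\HH\smallsetminus Y_n$ with
$$
h^b_Z(y_n)>\eps\,h(y_n)+n .
$$
This sequence is generic. In case (ii) we may pass to a subsequence whose terms are split at the same prime. By Proposition~\ref{hecke} or Proposition~\ref{special}, its images in all the $S_I$ are clustered. This contradicts Theorem~\ref{key}.

The assertion for the other components of $\Sh_K$ follows by right translation by an element of $G(\Af)$. This replaces $K$ by a conjugate, which satisfies the same conditions, and it preserves both kinds of sets $\HH$.

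In the general case, choose a level $K'\subset G^{\ad}(\Af)$ as in section~\ref{sec:galois}, and an open subgroup $K''\subset K$ whose image lies in $K'$. We obtain finite morphisms
$$
\Sh_K(G,X)\overset{f}{\longleftarrow}\Sh_{K''}(G,X)\overset{f'}{\longrightarrow}\Sh_{K'}(G^{\ad},X^{\ad}).
$$
They map components onto components. They extend to finite morphisms of the Baily--Borel compactifications, under which the inverse image of the boundary is the boundary. In case (i), the datum $(G^{\ad},X^{\ad})$ is the adjoint datum of one of Hodge type.

Every $y\in\HH$ has a preimage $y''$ such that $y'=f'(y'')$ lies in a fixed $\Sigma$-Hecke orbit in case (i), and is special and split at a prime of $\Sigma$ in case (ii). We may treat separately the finitely many components in which $y''$ can lie. Let $Z'$ be the scheme-theoretic image of $f^{-1}(Z)$ under $f'$. Away from the boundary it has codimension at least two. By Lemma~\ref{functor},
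$$
h^b_Z(y)\le h^{b'}_{Z'}(y')+O(1)
$$
for $y'\notin Z'$ and a suitable cutoff $b'$. Moreover $h(y')=O(h(y))$, because ample bundles pull back to ample bundles under finite morphisms. Finally, if $Y'$ is a proper closed subset of a component of $\Sh_{K'}$, then $f(f'^{-1}(Y'))$ is a closed subset of dimension less than $\dim S$. Hence the theorem for $Z'$ implies the theorem for $Z$.
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{cor:Ag} and \ref{cor:j}]
Let $\mathcal A$ be $\mathcal A_g$ in the first case and $\mathcal A_1^n=\mathbb A^n$ in the second. In the second case, let $\ZZ$ be defined by $f_1=f_2=0$; its generic fiber has codimension at least two. Take $G=\mathrm{GSp}_{2g}$, respectively $G=\mathrm{GL}_2^n$, with full level $3$. The points under consideration lift to a $\Sigma$-Hecke orbit in $\Sh_K$, respectively to special points which are split at $\ell$.

Enlarge $k$ so that the components of $\Sh_K$ are defined over it. For a component $S$, let $\mathcal S$ be the normalization of $\mathcal A\otimes\OO_k$ in $S$. It is finite over $\mathcal A\otimes\OO_k$. So a point of $\mathcal S$ is integral exactly where its image is, and its intersection number with the inverse image of $\ZZ$ equals that of its image with $\ZZ$. We now apply Lemma~\ref{model} and Theorem~\ref{main} to each component. It remains to note that $h=O(\max(1,h_F))$ in the first case, by \cite{Fa}, and that $h=O(1+\max_ih(j_i))$ in the second.
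\end{proof}

\end{document}
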